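\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\TT}{\mathbb T^2}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\sM}{\mathsf M}
\newcommand{\fP}{\mathfrak P}
\title{Exponential Mixing for the 2D Compressible Navier-Stokes System with Large Data and Large Random Forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

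\begin{document}
\maketitle

\begin{abstract}
We consider the two-dimensional barotropic compressible Navier-Stokes system with the viscosity law of Vaigant and Kazhikhov, driven by a bounded random force of arbitrary size. The pressure may follow the $\gamma$-law above any prescribed density and has a logarithmic cold part near vacuum. Besides the large force, the noise contains an arbitrarily weak non-degenerate force and a fine-scale stirring whose flow is arbitrarily $C^1$-close to the identity. We prove that there is exactly one stationary measure, that the law of every solution converges to it exponentially, and that time averages converge almost surely. The initial data, the Mach number and the Reynolds number are unrestricted. The density has no diffusion, and its damping by the pressure may be much weaker than the stretching by the flow. The proof rests on the fact that, in two dimensions, stretching is neutral on average in $H^{-1}$.
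\end{abstract}

\section{Introduction and main results}

We consider on $\TT=\R^2/\mathbb Z^2$ the system
\begin{equation}\label{NS}
\begin{cases}
\rho_t+\dv(\rho V)=0,\qquad V=u+w,\\
(\rho u)_t+\dv(\rho V\otimes u)-\mu\Delta u-\nabla\big((\mu+\lambda)\dv u\big)+\nabla P=f,
\end{cases}
\end{equation}
for the density $\rho$ and the velocity $u$. Here $f$ is a random force, and $w$ is a random divergence-free stirring field, that is, a transport noise of the form used in \cite{BFHZ,BFHMu}. For $w=0$ this is the barotropic compressible Navier-Stokes system. The viscosities and the pressure $P\in C^\infty(0,\infty)$ satisfy
\begin{equation}\label{law}
\mu>0,\qquad \lambda=b\rho^\beta,\qquad c_1(1+\rho^\gamma)\le\rho P'(\rho)\le c_2(1+\rho^\gamma),\qquad 1<\beta\le\gamma,
\end{equation}
with positive constants $\mu,b,c_1,c_2$. One example is $P=\rho^\gamma+c\log\rho$ with any $c>0$. Another is the $\gamma$-law on $[\rho_*,\infty)$, continued logarithmically below an arbitrarily small $\rho_*$. Cold pressures of this general kind appear in Bresch-Desjardins \cite{BD}.

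For constant viscosities, the classical theory gives local solutions \cite{Nash}, global solutions near equilibrium \cite{Hoff}, and global weak solutions \cite{Lions}. Vaigant-Kazhikhov \cite{VK} found that for $\lambda=\rho^\beta$ with $\beta>3$, large smooth solutions in 2D are global. Jiu-Wang-Xin \cite{JWX} allowed vacuum, Huang-Li \cite{HL} reached $\beta>4/3$, and Fan-Li-Li \cite{FLL} treated slip boundaries. Fan-Li-Wang \cite{FLW} then determined the large-time behavior: for $\beta>4/3$ the density stays bounded and the solution converges exponentially to the static state, even under a large potential force. Recently Fan-Jiang-Li-L\"u \cite{FJLL,FJLL2} obtained uniform bounds and exponential relaxation for all $\beta>1$, and global existence was extended to $\beta=1$ in \cite{FHL,LLY}. See \cite{SX} for the decay of 3D weak solutions under large potential forces.

In these results no energy is supplied, and the motion dies out. A large non-potential force keeps the fluid moving, possibly chaotically. The question of large-time behavior then becomes statistical: \emph{is there a single statistical equilibrium which attracts all solutions?} For the 2D incompressible equations the answer is yes for wide classes of noise; see Hairer-Mattingly \cite{HM} and Kuksin-Nersesyan-Shirikyan \cite{KNS}. For compressible fluids, Feireisl-Petzeltov\'a \cite{FP} found absorbing sets for the energy. Stationary solutions were constructed by Breit-Feireisl-Hofmanov\'a-Maslowski \cite{BFHM}, and in 1D by Coti Zelati-Glatt-Holtz-Trivisa \cite{CGT}; see also \cite{BFH,FFH}. These works establish existence. We have not found in the literature a uniqueness theorem for the stationary measure of the multi-dimensional compressible Navier-Stokes system. The aim of this paper is to prove one, with an exponential rate and in the large.

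We first describe the noise. Fix $0\le\chi\in C_c^\infty(0,1)$ with $\int\chi=1$. Let $\{e_k\}_{k\ge1}$ be the real trigonometric orthonormal basis of vector fields with zero mean. We take $f=f^{(1)}+f^{(2)}$, and the following three ingredients are independent.

\medskip
\noindent\textbf{(N1) The driving force.} The restrictions of $f^{(1)}$ to the intervals $[n,n+1]$ are independent copies of a random element of $C_c^\infty((0,1)\times\TT)$. This element has zero spatial mean, and for each $\ep>0$ its supremum norm is less than $\ep$ with positive probability.

\medskip
\noindent\textbf{(N2) A non-degenerate background.}
\[
f^{(2)}=\sum_{m\ge1}b_m\sum_{j\ge0}\sum_{k\le m}\eta_{mjk}\,\chi(2^mt-j)e_k(x),\qquad b_m>0,\quad \sum_m2^{sm}b_m<\infty\ \text{ for all }s.
\]
The $\eta_{mjk}$ are independent, with a common density $\mathsf p\in C^1(\R)$ supported in $[-1,1]$ and $\mathsf p(0)>0$.

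\medskip
\noindent\textbf{(N3) Fine-scale stirring.} Let $0<\delta\le1/2$, $1/r\in\{2,3,\dots\}$, $\tau=r^{3/2}$, and $\mathbf c(s)=(\cos\frac{2\pi s}r,\sin\frac{2\pi s}r)$. For $t\in[n,n+1]$,
\begin{equation}\label{w}
w=\frac{\delta r}{2\pi\tau}\Big(\chi\big(\tfrac{t-n}{\tau}\big)\,\mathbf a_n\cdot\mathbf c(x_2),\ \ \chi\big(\tfrac{t-n}{\tau}-1\big)\,\mathbf a_n'\cdot\mathbf c(x_1)\Big),
\end{equation}
where the $\mathbf a_n,\mathbf a_n'$ are independent and uniformly distributed in the unit disc.

\medskip
We assume $\|f\|_{C^2}\le M$ for all realizations of $f^{(1)}$ and all $\eta_{mjk}\in[-1,1]$. The constant $M$ is arbitrary.

Before the main result we fix some notation. We write $\|\cdot\|_s$ for the norm of $L^s(\TT)$, $\bar g=\int g\,dx$, $\{t\}$ for the fractional part of $t$, and $\dot g=g_t+V\cdot\nabla g$. Mass and momentum are conserved, so we use the phase space
\[
\mathcal X=\Big\{(\rho,u):\ \log\rho\in C^\alpha,\ u\in H^1,\ \int\rho\,dx=1,\ \int\rho u\,dx=0\Big\}.
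\]
Bounded sets in $\mathcal X$ refer to $\|\log\rho\|_{C^\alpha}+\|u\|_{H^1}$. The topology is given by
\[
\dist\big((\rho,u),(\rho',u')\big)=\|\rho-\rho'\|_\infty+\|u-u'\|_2 .
\]
A \emph{solution} satisfies \eqref{NS} in the sense of distributions and, locally in time,
\[
\log\rho\in L^\infty C^\alpha,\qquad u\in L^\infty H^1\cap CL^2,\qquad \dot u\in L^2L^2,\qquad \{t\}^{1/6}\nabla u\in L^2C^\alpha .
\]

\begin{theorem}\label{T}
Assume \eqref{law}, and let $M>0$ be arbitrary. There is $\alpha\in(0,1/3]$, and for each $\delta\in(0,1/2]$ there is $r_0>0$, such that the following holds for every noise satisfying {\rm(N1)--(N3)} with $r\le r_0$.

1) Every initial datum in $\mathcal X$ generates a unique global solution. The states $U_n=(\rho(n),u(n))$ form a Markov chain, which enters a fixed bounded set of $\mathcal X$ after a deterministic time and stays there.

2) The chain has exactly one stationary probability measure $\mathfrak m$ on $\mathcal X$. There is $c>0$ such that, for every $U_0\in\mathcal X$ and every Lipschitz function $\varphi$ on $(\mathcal X,\dist)$,
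\begin{equation}\label{mix}
\Big|\E\varphi(U_n)-\int\varphi\,d\mathfrak m\Big|\le C\operatorname{Lip}(\varphi)\,e^{-cn},\qquad n\ge0.
\end{equation}
The constant $C$ is uniform for $U_0$ in bounded sets.

3) For such $U_0$ and $\varphi$, almost surely $\frac1n\sum_{k<n}\varphi(U_k)\to\int\varphi\,d\mathfrak m$.
\end{theorem}

\begin{remark}
The initial data and the force may be arbitrarily large, and $\mu$, $b$, $P'$ may be arbitrarily small. In particular the Mach and Reynolds numbers are unrestricted. The numbers $\alpha$ and $r_0$ depend on $\mu,b,\beta,P,M,\chi$, and $r_0$ also on $\delta$. They do not depend on the initial data or on the $b_m$.
\end{remark}

\begin{remark}
The ingredients {\rm(N2)} and {\rm(N3)} can be as weak as one wishes, in the following sense. The force $f^{(2)}$ may be small in any $C^k$. In unit time the flow of $w$ moves points by at most $\delta r$, and its Jacobian matrix is within $3\delta$ of the identity, although it is not close to the identity in $C^2$. The stirring does not enter the energy balance. Written for $(\rho,V)$, system \eqref{NS} is the usual one with the force $f-\mu\Delta w+\rho(w_t+V\cdot\nabla w)$.
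\end{remark}

\begin{remark}
The theorem does not cover $w=0$, or the pure $\gamma$-law down to $\rho=0$. The stirring is needed for Lemma \ref{stretch}. The cold pressure prevents a large force from creating vacuum, where the density would lose its damping. We also do not treat $\beta>\gamma$ or domains with boundary.
\end{remark}

We now explain the proof. The known approaches to mixing need high frequencies to be stable. Here a variation $\sigma$ of the density is transported, is damped at a fixed rate $a$, and produces a velocity $v\sim\nabla\Delta^{-1}\sigma$. This velocity acts back through $v\cdot\nabla\rho$. As $\rho$ is only H\"older continuous uniformly in time, the loop must be closed in $H^{-1}$. But transport can amplify this norm at the rate $\|\nabla u\|_\infty$, which may far exceed $a$.

1. \emph{An absorbing set.} We show that the density is eventually bounded above and below, and bounded in a H\"older space, uniformly in $r$. The first bound adapts ideas of \cite{VK,Hoff,Des,FP,HL}, and uses the pressure as a damping term as in \cite{FLW}. For unforced flows the range $\beta>1$ is due to \cite{FJLL}.

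2. \emph{Stretching is neutral on average.} For a $2\times2$ matrix $\sM$ one has $\int_{S^1}|\sM e|^{-2}de=2\pi/|\det\sM|$, however large $\sM$ is. The stirring randomizes directions but hardly changes the future flow. So transport preserves the mean square $H^{-1}$ norm of high frequencies up to a constant, and any $a>0$ suffices. Averaged negative norms were used for passive scalars by Bedrossian-Flynn-Punshon-Smith \cite{BFP}, and for the Euler equations with rough noise by Coghi-Maurelli \cite{CM}. Alternating random shears go back to Pierrehumbert \cite{Pie}.

3. \emph{A kinetic norm.} Hoff \cite{Hoff2} compared densities in $H^{-1}$. For a nonlinear pressure this space is not preserved by multiplication by $P'(\rho)$. We therefore test $\sigma$ against functions of both $x$ and the density, in the spirit of kinetic formulations \cite{LPT}. In the resulting norm the feedback $v\cdot\nabla\rho$ is small.

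4. \emph{Low frequencies.} We remove them by a non-anticipating displacement of the fluid, which is realized by a variation of $f^{(2)}$. Integration by parts then gives a gradient estimate of Hairer-Mattingly type \cite{HM,HM2}. The form of (N2) follows the Haar noise of \cite{KNS}.

Section \ref{S2} collects the tools. Section \ref{S3} constructs the absorbing set, Section \ref{S4} treats the linearized system, and Section \ref{S5} proves Theorem \ref{T}.

\section{Preliminary}\label{S2}

\subsection{Technical tools}

Let $\Delta^{-1}$ annihilate constants, and put $\mathcal R_{ij}=\partial_i\partial_j\Delta^{-1}$. We use the commutator estimates of Calder\'on and Coifman-Meyer \cite{CoM}.

\begin{lemma}\label{comm}
For $1<s<\infty$,
\[
\|\nabla[g,\mathcal R_{ij}]h\|_3\le C\|\nabla g\|_6\|h\|_6,\qquad \|\nabla[g,\mathcal R_{ij}]h\|_s\le C\|\nabla g\|_\infty\|h\|_s .
\]
By duality, $\|[g,\mathcal R_{ij}]h\|_2\le C\|\nabla g\|_\infty\|h\|_{H^{-1}}$.
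\end{lemma}

For $K\ge1$ let $S_K=e^{K^{-2}\Delta}$ and $Q_K=I-S_K$. Let $H^{-1}_K$ be the dual of $H^1$ equipped with the norm $(\|\nabla g\|_2^2+K^2\|g\|_2^2)^{1/2}$.

\begin{lemma}\label{heat}
For $K\ge1$ and $K_0>0$,
\begin{align}
\|Q_Kg\|_\infty+\|K\partial_KS_Kg\|_\infty&\le CK^{-1/3}\|\nabla g\|_3,\label{h1}\\
\|S_Kg\|_\infty&\le|\bar g|+CK_0\|g\|_2+C\log^{1/2}(e+K/K_0)\|\nabla g\|_2,\label{h2}\\
\|[g,S_K]h\|_\infty&\le CK^{-1/3}\min\{\|\nabla g\|_6\|h\|_6,\ \|\nabla g\|_\infty\|h\|_3\},\label{h3}\\
\|Q_Kh\|_{H^{-1}}+K^{-1}\|S_Kh\|_2&\le C\|h\|_{H_K^{-1}},\label{h4}\\
\|[g,S_K]h\|_2+K^{-1}\|\nabla[g,S_K]h\|_2&\le C\|\nabla g\|_\infty\|h\|_{H_K^{-1}}.\label{h5}
\end{align}
\end{lemma}
\begin{proof}
Estimates \eqref{h1} and \eqref{h3} follow from the Morrey and H\"older inequalities, and \eqref{h2}, \eqref{h4} from Fourier series. For \eqref{h5}, write $h=Kh_0+\dv h_1$ with $\|h_0\|_2+\|h_1\|_2\le C\|h\|_{H^{-1}_K}$. If $k_K$ is the heat kernel, the commutator has the kernel $k_K(x-y)(g(x)-g(y))$. Its Schur norm is at most $CK^{-1}\|\nabla g\|_\infty$. One derivative in $x$, and one in $y$, each cost a factor $CK$.
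\end{proof}

\begin{lemma}\label{ode}
Let $y\ge0$ satisfy $y'+cy^s\le g$, where $c,s>0$, $g\ge0$ and $\int_t^{t+1}g\le g_0$ for all $t$. Then $y$ is bounded in terms of $y(0)$, and $y\le C(c,s,g_0)$ after a time depending on $y(0)$.
\end{lemma}
Indeed, $y$ drops by at least $1$ on each unit interval on which $cy^s\ge g_0+1$.

\subsection{Basic identities}

Call $(f,w)$ \emph{admissible} if the following two conditions hold. First, $f$ is a locally uniform limit of smooth fields which have zero spatial mean, have $C^2$ norm at most $M$, and vanish to infinite order at integer times. Second, on each $[n,n+1]$, $w$ has the form \eqref{w} for some $r$, $\delta$ and $|\mathbf a_n|,|\mathbf a_n'|\le1$. This includes $w=0$. Uniformly in $r$,
\begin{equation}\label{wb}
\int_n^{n+1}\Big(\|\nabla w\|_\infty+r^{-1/2}\|w\|_\infty^2+\{t\}\|\nabla w\|_\infty^2\Big)dt\le C.
\end{equation}

Normalize $P(1)=0$, and set
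\[
\nu=2\mu+\lambda,\quad d=\dv u,\quad \omega=\rot u,\quad F=\nu d-P,\quad \theta=\int_1^\rho\frac{\nu(s)}s\,ds,\quad q=\frac{\rho(P'-\nu'd)}{\nu}.
\]
Write $P=p(\theta)$. By \eqref{law}, $p'=\rho P'/\nu\ge a$ for some $a>0$, and $p'\le C$ for $\theta\le0$. We also use
\[
\cT g=g_t+\dv(gV),\qquad \cL v=\mu\Delta v+\nabla\big((\mu+\lambda)\dv v\big).
\]
System \eqref{NS} becomes
\begin{equation}\label{flux}
\dot\theta+p(\theta)=-F,\qquad \rho\dot u=\nabla F+\mu\nabla^\perp\omega+f.
\end{equation}
As in \cite{VK}, let $\psi=\Delta^{-1}\dv(\rho u)$. Then
\begin{equation}\label{psi}
F-\bar F=\dot\psi-\cC,\qquad \cC=[V_j,\mathcal R_{ij}](\rho u_i)+\Delta^{-1}\dv f.
\end{equation}
Hence for any smooth $\ell=\ell(\rho)$,
\begin{equation}\label{test}
\frac d{dt}\int\ell\psi+\int(\ell-\bar\ell)P=\int(\ell-\bar\ell)\nu d+\int\psi(\ell-\rho\ell')d+\int\ell\,\cC .
\end{equation}

Finally, vary a smooth solution while keeping the mass of each particle fixed. Let $\xi$ and $z$ be the variations of the position of a particle and of its value of $u$, and let $h$ be the variation of $f$. Test the momentum equation against a field $\phi$ attached to the particles. The variations of $\rho$, $dx$, $\nabla u$, $\nabla\phi$ are $-\rho\dv\xi$, $\dv\xi\,dx$, $\nabla z-\nabla u\nabla\xi$, $-\nabla\phi\nabla\xi$. Therefore
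\begin{equation}\label{var}
\rho\dot z-\cL z=h+\dv\big(\mathbb B\nabla\xi+\xi\otimes f\big),
\end{equation}
where the tensor $\mathbb B$ is smooth in $\rho$ and affine in $\nabla u$. In particular, translation in time gives \eqref{var} with $(\xi,z,h)=(V,\dot u,f_t)$.

\section{An absorbing set}\label{S3}

In Lemmas \ref{en}--\ref{hol}, $(\rho,u)$ is a smooth solution on its life span, $(f,w)$ is smooth and admissible, and the data range over a bounded subset of $\mathcal X$. We call a bound \emph{absorbing} if it holds
\begin{itemize}
\item for all $t\ge0$, with a constant depending on that subset, and
\item after a time depending on that subset, with a \emph{universal} constant, that is, one depending only on $\mu,b,\beta,P,M,\chi$.
\end{itemize}
Each proof is to be read twice: from $t=0$, and from a time at which the preceding bounds have become universal. No constant in these lemmas depends on $r$.

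\subsection{Upper and lower bounds of the density}

Set
\[
E=1+\int\Big(\frac12\rho|u|^2+\rho\int_1^\rho\frac{P(s)}{s^2}ds\Big)dx,\qquad D=\int(\nu d^2+\mu\omega^2)dx,\qquad D_1=1+D+\|w\|_\infty^2 .
\]
Then $E'+D=\int f\cdot u$, so $E'+D/2\le C$. Moreover $E$ is comparable to $\int\rho|u|^2+E_1+E_2$, where $E_1=\int\rho^\gamma\ge1$ and $E_2=\int(\log\rho)_-$.

\begin{lemma}\label{en}
The bound $E(t)+\int_t^{t+1}D_1\le C$ is absorbing.
\end{lemma}
\begin{proof}
Fix $0<\ep<1-1/\gamma$. As $s\downarrow1$, $\|\rho\|_s$ is bounded by an arbitrarily small power of $E$. Since $\int\rho u=0$, Poincar\'e's inequality gives $\|u\|_{s}\le C_sE^{\ep/4}D^{1/2}$ for all $s<\infty$. Take $\ell=\rho/(1+\rho)$ in \eqref{test}. Then
\[
\Big|\int\ell\psi\Big|\le CE^{1/2},\qquad \int\nu|d|\le CE_1^{1/2}D^{1/2},\qquad \int\rho|u|^2+\|\psi\|_2\|d\|_2+\|\cC\|_1\le CE^\ep D_1 .
\]
By concavity, $\bar\ell=\ell(\rho_\circ)$ with $\rho_\circ\le1$. Half of the mass lies in $\{\rho^{\gamma-1}\le2E_1\}$, so $\bar\ell\ge cE_1^{-1/(\gamma-1)}$. The function $(\ell-\bar\ell)(P-P(\rho_\circ))$ is non-negative. It is at least $c\rho^\gamma$ where $\rho\ge3$, and at least $c\bar\ell\log(\rho_\circ/\rho)$ where $\rho\le\rho_\circ/4$. Thus
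\[
\int(\ell-\bar\ell)P\ge cE_1+cE_1^{-1/(\gamma-1)}E_2-C .
\]
Since $E_1+E_1^{-1/(\gamma-1)}E_2\ge c(E_1+E_2)^{1-1/\gamma}$, we obtain
\[
\frac d{dt}\int\ell\psi+cE^{1-1/\gamma}\le CE^\ep D_1.
\]
For small $\eta>0$, $Z=E^{1+\ep}+\eta\int\ell\psi$ is comparable to $E^{1+\ep}$ and satisfies $Z'+cE^{1-1/\gamma}\le CE^\ep(1+\|w\|_\infty^2)$. Apply Lemma \ref{ode} to $Z^{1/(1+\ep)}$, and then integrate $E'+D/2\le C$.
\end{proof}

From now on $\|u\|_{s}\le C_sD^{1/2}$ for $s<\infty$, and $|\bar F|\le C(1+D^{1/2})$.

\begin{lemma}\label{Lp}
For each $s<\infty$, the bound $\|\rho\|_s\le C_s$ is absorbing.
\end{lemma}
\begin{proof}
For large $k$ put $\Phi=(\theta+\psi)_+$, $y=\|\Phi\|_{L^k(\rho dx)}$, $\varkappa=\|\rho\|_{k\beta+1}$, and $s=k+1/\beta<k\beta+1$. By \eqref{flux} and \eqref{psi},
\[
\dot\theta+\dot\psi+p(\theta)=\cC-\bar F .
\]
Where $\Phi>0$ we have $p(\theta)\ge a\Phi-C|\psi|$. The H\"older, Sobolev and Calder\'on-Zygmund inequalities give
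\[
\|g\|_{L^k(\rho dx)}\le\varkappa^{1/k}\|g\|_s,\qquad \|\psi\|_s\le C\varkappa^{1/2},\qquad \|\cC\|_s\le C\varkappa D_1 .
\]
So $y'+ay\le C\varkappa^{1+1/k}D_1$. Also $\varkappa^{\beta+1/k}=\|\rho^\beta\|_{L^k(\rho dx)}\le C(1+y+\varkappa^{1/2+1/k})$, whence $\varkappa^{\beta+1/k}\le C(1+y)$. As $\beta>1$, Lemma \ref{ode} applies to $(1+y)^{k(\beta-1)/(k\beta+1)}$.
\end{proof}

Let $B=\|\sqrt\rho\,\dot u\|_2$.

\begin{lemma}\label{Linf}
The bound $\|\theta(t)\|_\infty+\|u(t)\|_{H^1}+\int_t^{t+1}B^2\le C$ is absorbing.
\end{lemma}
\begin{proof}
Fix an integer $j\ge0$, and let
\[
J=[j-1,j+1]\cap[0,\infty),\qquad N=e+\sup_J\|\theta\|_\infty,\qquad \varsigma=\max\{1/\beta,1/2\}<1 .
\]
On $J$ we have $\rho\le R:=CN^{1/\beta}$. Below, $\ep>0$ is arbitrarily small and may change from line to line.

\textit{Step 1. The pressure in $L^2$.}
Let $\ell(\rho)\le0$ be smooth, equal to $\log\rho$ for $\rho\le1/2$ and to $0$ for $\rho\ge1$. Then $\|\ell\|_1\le C$ and $\|\ell\|_\infty\le CN$. By Lemmas \ref{en} and \ref{Lp}, $\|\psi\|_s\le C_s$ for $s<\infty$, and $\|\cC\|_s\le C_sD_1^{1/2}$ for $s<2$. Interpolating the norms of $\ell$ in \eqref{test}, we find
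\[
\frac d{dt}\int\ell\psi+c\|\ell\|_2^2\le CN^\ep D_1^{1/2}(1+\|\ell\|_2),\qquad \Big|\int\ell\psi\Big|\le CN^\ep .
\]
Hence $\int_J\|\ell\|_2^2\le CN^\ep$. Note that $\|P\|_2\le C(1+\|\ell\|_2)$. Define
\[
A^2=C_1+\int\Big(\frac{F^2}\nu+\mu\omega^2+\ell^2-2f\cdot u\Big)dx,\qquad B_1=B+A^2 .
\]
For large $C_1$, $A\ge e$ and $A^2$ is comparable to $1+D+\|\ell\|_2^2$. Thus $\int_JA^2\le CN^\ep$.

\textit{Step 2. A logarithmic estimate.}
Multiply the second equation of \eqref{flux} by $\dot u$. We use
\[
\dv\dot u=\dot F/\nu-qd+O(|\nabla V||\nabla u|),\qquad \rot\dot u=\dot\omega+O(|\nabla V||\nabla u|),
\]
together with $\int f\cdot\dot u=\frac d{dt}\int f\cdot u+O(A^2+\|w\|_\infty^2)$. Since $P\le0$ on the support of $\ell$, also
\[
\frac d{dt}\int\ell^2=\int(\ell^2-2\rho\ell\ell')d\le C\int\ell^2|F|+CA^2 .
\]
With $W=1+\rho^\gamma+|\ell|+|\nabla u|$, so that $|q|+|F|/\nu\le CW$, this gives
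\[
\tfrac12(A^2)'+B^2\le C\int(|F|+|\omega|)(W^2+|\nabla w|W)+C(A^2+\|w\|_\infty^2).
\]
By \eqref{flux} and interpolation,
\begin{equation}\label{el}
\begin{gathered}
\|(F,\omega)\|_2\le CN^{1/2}A,\qquad \|(F,\omega)\|_{H^1}\le C\sqrt R\,B_1,\\
\|W\|_2\le CA,\qquad \|W\|_6\le N^CA^{1/3}B_1^{2/3}.
\end{gathered}
\end{equation}
For large $s$, the Gagliardo-Nirenberg inequality therefore yields
\[
\int(|F|+|\omega|)W^2\le\|(F,\omega)\|_s\|W\|_2^{2-3/s}\|W\|_6^{3/s}\le CN^{C/s}\sqrt R\,A^2B_1 .
\]
Consequently
\[
(\log A^2)'+cB_1^2/A^2\le C\big(N^\ep RA^2+N^{1/2}\|\nabla w\|_\infty+\|w\|_\infty^2\big).
\]
Integrate from a time in $[j-1,j]$ at which $A^2\le CN^\ep$, or from $0$ if $j=0$. A bound on the positive variation of $\log A\ge1$ also bounds its total variation. Using the Cauchy-Schwarz inequality and Step 1 for the last term, we get
\begin{equation}\label{log}
\sup_{[j,j+1]}\log A+\int_j^{j+1}\Big(\frac{B_1^2}{A^2}+\frac{|A'|}A+\sqrt R\,B_1\Big)dt\le CN^{\varsigma+\ep}.
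\end{equation}

\textit{Step 3. The flux along particle paths.}
By \eqref{h2} and \eqref{log}, $\|S_Au\|_\infty\le N^CA$ on $[j,j+1]$. Moreover $\|Q_Au\|_s\le CA^{1-2/s}$ for $2\le s<\infty$, and so $\|\rho S_Au\|_2\le CR$. Interpolation gives
\begin{equation}\label{mom}
\|\rho u\|_s\le N^CA^{1-2/s},\qquad s=3,6.
\end{equation}
Let $K(t)=N^nA(t)$, where $n$ is a large constant. By \eqref{psi},
\[
F=S_KF+(Q_K\psi)^{\textstyle\cdot}+K'\partial_KS_K\psi+[V_i,S_K]\partial_i\psi-Q_K\cC .
\]
By \eqref{h2} with $K_0=A/N$, $\|S_KF\|_\infty\le CN^\ep\sqrt R\,B_1$. By \eqref{h1} and \eqref{mom},
\[
\|Q_K\psi\|_\infty+\|K\partial_KS_K\psi\|_\infty\le1 .
\]
By Lemma \ref{comm}, \eqref{h1}, \eqref{h3}, \eqref{el} and \eqref{mom}, the last two terms are bounded by
\[
C+CK^{-1/3}\big(\|\nabla u\|_6\|\rho u\|_6+\|\nabla w\|_\infty\|\rho u\|_3\big)\le C\big(B_1+\|\nabla w\|_\infty\big).
\]
So along every path of $V$, $|\int_j^tF|\le Y_j:=CN^{\varsigma+\ep}$ for $t\in[j,j+1]$.

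\textit{Step 4. Iteration.}
By \eqref{flux}, $(|\theta+\int_j^tF|-Y_j)_+$ decays at the rate $a$ along each path. Put $x_j=\|\theta(j)\|_\infty$, $m_j=\sup_{[j,j+1]}\|\theta\|_\infty$ and $m_{-1}=0$. Since $\varsigma+\ep<1$, for any $\eta>0$,
\[
m_j\le x_j+2Y_j,\qquad x_{j+1}\le e^{-a}x_j+2Y_j,\qquad Y_j\le\eta(m_{j-1}+m_j)+C_\eta .
\]
For small $\eta$, the sequence $x_j+\sqrt\eta\,m_{j-1}$ therefore obeys a contracting affine inequality. This bounds $\theta$, and \eqref{log} gives the rest.
\end{proof}

\subsection{H\"older bound of the density}

\begin{lemma}\label{sec}
Let $G=1+\|(F,\omega)\|_{W^{1,3}}$. The bound
\[
\int_n^{n+1}\big(\{t\}\|\nabla\dot u\|_2^2+\{t\}^{1/3}G^2+G^{4/3}\big)dt\le C
\]
is absorbing.
\end{lemma}
\begin{proof}
Test \eqref{var}, with $(\xi,z,h)=(V,\dot u,f_t)$, against $\dot u$. Since $\|\nabla u\|_4^4\le C(1+B^2)$,
\begin{equation}\label{B2}
(B^2)'+c\|\nabla\dot u\|_2^2\le C\big(1+B^2+\|\nabla w\|_\infty^2\big).
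\end{equation}
Multiply by $\{t\}$ and use \eqref{wb}. The remaining terms follow from $G\le C(1+B^{2/3}\|\dot u\|_{H^1}^{1/3})$ and H\"older's inequality in time.
\end{proof}

\begin{lemma}\label{hol}
There is a universal $\alpha\in(0,1/3]$ for which the bound $\|\theta(t)\|_{C^\alpha}\le C$ is absorbing. Moreover $\|\nabla u\|_{C^\alpha}\le CG$.
\end{lemma}
\begin{proof}
For $s\le1/3$ let $H_s$ be the $C^s$ seminorm of $\theta$. Let $\Omega(l)$ be the modulus of continuity of $\theta$. Comparing two particles in \eqref{flux}, we have, in integrated form,
\begin{equation}\label{Hs}
H_s'\le\big(s\|\nabla V\|_\infty-a\big)H_s+CG .
\end{equation}
Since $d=(F+P)/\nu$, a Littlewood-Paley decomposition gives
\begin{equation}\label{lip}
\|\nabla u\|_\infty\le CG\Big(1+\sum_{j\ge0}\Omega(2^{-j})\Big).
\end{equation}
The sum is at most $C_s\log(e+H_s)$. So Gronwall's inequality bounds $H_s$ on finite intervals in terms of $H_s(0)$.

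Now work at times when the preceding bounds are universal, say $|\theta|\le\theta_0$. As $\|(d,\omega)\|_\infty\le CG$, the field $V$ is log-Lipschitz, with a constant whose integral over unit intervals is bounded. Following two particles backward for a time $m$ yields $\Omega(l)\le Ce^{-am}+C_ml^{c_m}$. Hence for each $\ep>0$ there is a universal $j_\ep$ such that $\Omega(2^{-j_\ep})\le\ep$ after some time $t_\ep$. For $j\ge j_\ep$ we then have $\Omega(2^{-j})\le\sqrt{\ep H_s}\,2^{-js/2}$, and \eqref{lip} gives
\begin{equation}\label{lip2}
s\|\nabla u\|_\infty\le G\big(sC_\ep+C\sqrt{\ep H_s}\big),\qquad t\ge t_\ep .
\end{equation}

Suppose that the integral of $s\|\nabla V\|_\infty$ over each subinterval of $[t',t]$ of length at most one is at most $a/2$. Then \eqref{Hs} implies
\begin{equation}\label{dec}
H_s(t)\le e^{a(1-t+t')/2}H_s(t')+C_2
\end{equation}
with a universal $C_2$. Put $H_*=e^{a/2}(2\theta_0+1)+C_2+1$. By \eqref{lip2} and \eqref{wb}, we can choose first $\ep$ and then $\alpha$ with the following property. If $s\le\alpha/2$ and $H_s\le H_*$ on $[t',t]\subset[t_\ep,\infty)$, then \eqref{dec} holds for both exponents $s$ and $2s$.

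For $s=2^{-k}\alpha$ with $k$ large, depending on the set of data,
\[
H_s(t_\ep)\le(2\theta_0)^{1-2^{-k}}H_\alpha(t_\ep)^{2^{-k}}\le2\theta_0+1 .
\]
By \eqref{dec} and continuity, $H_s\le H_*$ for all $t\ge t_\ep$. Then \eqref{dec} for $2s$ shows that $H_{2s}\le H_*$ from some time on. After $k$ such steps we reach $H_\alpha$. The last assertion is the Schauder estimate for the div-rot system.
\end{proof}

\subsection{Well-posedness and further estimates}

\begin{proposition}\label{wp}
Each datum in $\mathcal X$ and each admissible pair generate a unique global solution, and it obeys the bounds of Lemmas \ref{en}--\ref{hol}.

Let $U_0^k\to U_0$ be a bounded sequence of data, and let $f^k\to f$ uniformly on $[0,T]$. Suppose that on each unit interval either $r$ is fixed and the amplitudes of $w^k$ converge to those of $w$, or $r_k\to0$ and $w=0$. Then the solutions converge in $C([0,T];C^0\times L^2)$, and $u^k\to u$ in $L^1(0,T;C^1)$.
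\end{proposition}
\begin{proof}
Smooth local solutions exist by the classical theory. The lemmas above bound $\log\rho$ and $\int\|\nabla V\|_\infty$. Differentiating \eqref{flux} then bounds $\nabla\theta$ in $L^\infty L^3$ on finite intervals. The usual higher order energy estimates close from here, as in \cite{VK,JWX}. So smooth solutions are global.

For bounded data, $u_t=\dot u-V\cdot\nabla u$ is bounded in $L^2L^{3/2}$, $\rho_t$ in $L^2H^{-1}$, and $\nabla u$ in $L^{4/3}C^\alpha$. This gives compactness in the stated spaces, and limits are solutions. Existence follows by approximation, and the convergence statement follows from uniqueness.

For uniqueness we use the flow $X$ of $V$, as in \cite{DM}. The field $\hat u=u\circ X$ satisfies
\[
\rho_0\hat u_t=\dv\big(\mathbb A\nabla\hat u-\Pi\big)+\det DX\,f(t,X),\qquad X_t=\hat u+w(t,X),
\]
where $\mathbb A$ and $\Pi$ are smooth functions of $(\rho_0,DX)$ and $\mathbb A$ is coercive. Let $z$ and $\xi$ be the differences of $\hat u$ and of $X$ for two solutions. On $[0,1]$,
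\begin{equation}\label{uq}
\begin{gathered}
\|\xi(t)\|_{H^1}^2\le Ct\int_0^t\|z\|_{H^1}^2,\\
\frac d{dt}\int\rho_0|z|^2+c\|\nabla z\|_2^2\le C\big(1+\|\nabla u\|_\infty^2\big)\|\xi\|_{H^1}^2+C\|z\|_2^2 .
\end{gathered}
\end{equation}
Since $t\|\nabla u\|_\infty^2\in L^1(0,1)$, Gronwall's inequality gives $z=0$. Repeat on the following unit intervals.
\end{proof}

Thus there is a universal $R_0$ such that
\[
\mathcal B=\big\{(\rho,u)\in\mathcal X:\ \rho\ge1/R_0,\ \|\rho\|_{C^\alpha}\le R_0,\ \|\nabla u\|_2\le R_0\big\}
\]
absorbs every bounded set. This proves part 1) of Theorem \ref{T}. We need two more sets.
\begin{itemize}
\item $\mathcal K$ is the closure of the set of states reached from $\mathcal B$ at integer times $n\ge0$, under all admissible pairs. It is bounded, compact, invariant, and independent of $r$.
\item For fixed $r$, $\mathcal S\subset\mathcal K$ is the set of states reached at integer times $n\ge1$ from smooth data in $\mathcal B$, under smooth admissible pairs with this $r$.
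\end{itemize}

\begin{lemma}\label{high}
For smooth solutions with this $r$ starting in $\mathcal S$, and for all $t\ge0$,
\[
\|(F,\omega)\|_{W^{1,4}}+\|\nabla u\|_{C^\alpha}+\int_t^{t+1}\big(\|\dot F\|_{H^1}^2+\|\dot u\|_{W^{1,4}}^2+\|\nabla F\|_\infty^2\big)\le C_r .
\]
\end{lemma}
\begin{proof}
We start from $\mathcal B$ and prove the bound for $t\ge1$. By \eqref{B2}, $B$ and hence $\|\nabla V\|_4$ are bounded for $t\ge1/2$. Let $\Xi=\mathbb B\nabla V+V\otimes f$. Then $\|\Xi\|_2\le C_r$ and $\|\dot\Xi\|_2\le C_r(1+\|\nabla V\|_\infty)(1+\|\nabla\dot u\|_2)$. Testing \eqref{var} for $z=\dot u$ against $\ddot u$ gives
\[
\frac d{dt}\int\Big(\frac\mu2|\nabla\dot u|^2+\frac{\mu+\lambda}2(\dv\dot u)^2+\Xi:\nabla\dot u\Big)+\frac12\int\rho|\ddot u|^2\le C_r(1+\|\nabla V\|_\infty)(1+\|\nabla\dot u\|_2^2).
\]
By the uniform Gronwall lemma, $\|\dot u\|_{H^1}+\int_t^{t+1}\|\ddot u\|_2^2\le C_r$ for $t\ge1$. With \eqref{flux} this bounds the first two terms.

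The material derivative of \eqref{flux} now bounds $\nabla\dot F$ and $\nabla\dot\omega$ in $L^2L^2$. Since $\dv\dot u-\dot F/\nu$ and $\rot\dot u-\dot\omega$ are bounded, $(\dot F,\dot\omega)$ is bounded in $L^2H^1$ and $\dot u$ in $L^2W^{1,4}$. So $\rho\dot u$, and with it $\nabla F$, is bounded in $L^2C^\alpha$.
\end{proof}

\section{The linearized system}\label{S4}

In this section $(\rho,u)$ is the random smooth solution starting from a point of $\mathcal S$, on an interval $[0,T]$ with $T\in\mathbb N$. All estimates are uniform in that point. We shall choose $T$, then $r$, and then a large frequency $L\ge1$. Constants $C_0$ are independent of $T,r,L$. Constants $C$ may depend on $T$ and $r$ but not on $L$. Constants $C_L$ may depend on all three.

The variation $\zeta=(\sigma,v)$ of $(\rho,u)$ under a variation $h$ of $f$ with zero mean solves
\begin{equation}\label{lin}
\begin{cases}
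\cT\sigma+\dv(\rho v)=0,\\
\rho(\dot v+v\cdot\nabla u)+\sigma\dot u=\cL v-\nabla(\nu q\sigma/\rho)+h .
\end{cases}
\end{equation}
A \emph{tangent vector} is a smooth pair with $\int\sigma=0$ and $\int(\rho v+\sigma u)=0$. These conditions are preserved by \eqref{lin}.

If $\sigma(0)=0$, then $\zeta=(-\dv(\rho\xi),\,z-\xi\cdot\nabla u)$, where $(\xi,z)$ solves \eqref{var} together with
\begin{equation}\label{xi}
\dot\xi=z+\xi\cdot\nabla w,\qquad \xi(0)=0 .
\end{equation}
The energy estimate for this system is
\begin{equation}\label{ez}
\|z\|_{L^\infty L^2}+\|z\|_{L^2H^1}+\|\xi\|_{L^\infty H^1}\le C\big(\|z(0)\|_2+\|h\|_{L^2H^{-1}}\big).
\end{equation}
We use \eqref{var}, \eqref{xi} to define the response to any $h\in L^2H^{-1}$.

\subsection{A kinetic norm}

For functions $\phi(x,\vartheta)$ on $\TT\times\R$, let $|\cdot|_j$ denote the $H^j(\R)$ norm in $\vartheta$. Put
\[
\|\phi\|_{\mathcal H}^2=\int_{\TT}\big(|\nabla_x\phi|_1^2+L^2|\phi|_1^2+L|\phi|_2^2\big)dx,\qquad
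\|\sigma\|_*=\sup_{\|\phi\|_{\mathcal H}\le1}\int\sigma(x)\phi(x,\theta(x))dx .
\]
The norm $\|\cdot\|_*$ is taken with the density at the time under consideration.

\begin{lemma}\label{kin}
For any smooth function $m$ on $\R$,
\begin{gather}
\|\sigma\|_{H_L^{-1}}\le C_0\|\sigma\|_*,\qquad \|\sigma\|_*\le C_0L^{-1}\|\sigma\|_2,\qquad \|S_L\sigma\|_*\le C_0\|\sigma\|_*,\label{k1}\\
\|m(\theta)\sigma\|_*\le C_0(m)\|\sigma\|_*,\qquad \|F\sigma\|_*+\|q\sigma\|_*\le C\|\sigma\|_* .\label{k2}
\end{gather}
Moreover, there are numbers $\ep_L\to0$ as $L\to\infty$ such that
\begin{equation}\label{k3}
\|v\cdot\nabla\rho\|_*\le\ep_L\big(\|v\|_2+\|\dv v\|_*\big).
\end{equation}
\end{lemma}
\begin{proof}
For the first inequality in \eqref{k1}, use $\phi(x)$ times a cut-off in $\vartheta$ which equals $1$ on the range of $\theta$. The second follows from $H^1(\R)\subset L^\infty$, and the third from these two and \eqref{h4}. For \eqref{k2}, multiplication by a compactly supported $m(\vartheta)$ is bounded on $\mathcal H$. So is multiplication by $F\in W^{1,4}$, because $H^1\subset L^4$. Finally, $q$ has the form $m_0(\theta)+Fm_1(\theta)$.

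By \eqref{k2}, it suffices to prove \eqref{k3} for $v\cdot\nabla\theta$. Given $\eta\in(0,1)$, Lemma \ref{hol} provides a smooth $\theta_\eta$ with $|\theta-\theta_\eta|\le\eta$ and $|\nabla\theta_\eta|\le C_\eta$. Let $\chi_1\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and set
\[
\Psi(x,\vartheta)=\chi_1\Big(\frac{\vartheta-\theta_\eta(x)}\eta\Big)\int_{\theta_\eta(x)}^\vartheta\phi(x,\vartheta')d\vartheta' .
\]
On the graph of $\theta$ we have $\partial_\vartheta\Psi=\phi$. Hence
\[
\int\phi(x,\theta)\,v\cdot\nabla\theta=-\int\Psi(x,\theta)\dv v-\int v\cdot(\nabla_x\Psi)(x,\theta)\le C_0\|\Psi\|_{\mathcal H}\big(\|v\|_2+\|\dv v\|_*\big).
\]
In $\vartheta$, the function $\Psi$ is supported in an interval of length $4\eta$, and $|\partial_\vartheta\Psi|\le C_0|\phi|_1$. Arguing likewise for the other derivatives,
\[
|\Psi|_1\le C_0\sqrt\eta\,|\phi|_1,\qquad |\Psi|_2\le C_\eta|\phi|_1,\qquad |\nabla_x\Psi|_1\le C_0\sqrt\eta\,|\nabla_x\phi|_1+C_\eta|\phi|_1 .
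\]
Therefore $\|\Psi\|_{\mathcal H}\le(C_0\sqrt\eta+C_\eta L^{-1/2})\|\phi\|_{\mathcal H}$. Let first $L\to\infty$ and then $\eta\to0$.
\end{proof}

We write $\cN(\sigma)=\|\sigma\|_*+\|\sigma\|_{H^{-1}}$. By Lemma \ref{kin},
\begin{equation}\label{Nxi}
\cN\big(\dv(\rho\xi)\big)\le C\big(\|\xi\|_2+\|\dv\xi\|_*\big)\le C\|\xi\|_{H^1}.
\end{equation}

\subsection{Averaged decay under transport}

Let $X_t$ be the flow of $V$, and let $\sM(x)=DX_T(x)$. Since $\det\sM=\rho(0)/\rho(T)\circ X_T$, this determinant lies between $1/C_0$ and $C_0$.

\begin{lemma}\label{stretch}
For each $T$ there is $r_0(T)>0$ such that, for $r\le r_0(T)$,
\[
\sup_{x\in\TT,\ |e|=1}\E\,|\sM(x)e|^{-2}\le C_0 .
\]
\end{lemma}
\begin{proof}
Fix $x$, and let $\mathbf c^\perp$ be $\mathbf c$ rotated by $\pi/2$. Put
\[
s_n=\mathbf a_n\cdot\mathbf c^\perp\big((X_n(x))_2\big),\qquad s_n'=\mathbf a_n'\cdot\mathbf c^\perp\big((X_{n+\tau}(x))_1\big),
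\]
\[
\mathsf S_n=\begin{pmatrix}1&\delta s_n\\0&1\end{pmatrix},\qquad \mathsf S_n'=\begin{pmatrix}1&0\\\delta s'_n&1\end{pmatrix}.
\]
Each of these numbers is the projection of a new rotation invariant vector on a unit vector determined by the past. So, conditionally on $f$, the variables $s_0,s_0',s_1,\dots$ are independent, lie in $[-1,1]$, and have densities at most $2/\pi$.

We have $\|u\|_\infty\le C_0\|\nabla u\|_3\le C_0(1+B^{1/3})$. By Lemmas \ref{Linf}, \ref{sec} and \ref{hol},
\[
\int_n^{n+2\tau}\|u\|_\infty\le C_0\tau^{5/6}=C_0r^{5/4},\qquad \int_n^{n+2\tau}\|\nabla u\|_\infty\le C_0\tau^{1/4}.
\]
During each shear, the coordinate on which it depends thus moves by $o(r)$. Hence the Jacobian matrix of the flow from time $n$ to time $n+2\tau$ is $\mathsf S_n'\mathsf S_n+o(1)$ as $r\to0$.

Let $u^0$ be the solution with the same data and the same $f$, but with $w=0$. Let $\sM_n$ be the Jacobian matrix of its flow from time $n$ to time $n+1$, along its path through $x$. The matrices $\sM_n$ do not depend on the stirring. By Proposition \ref{wp}, and the compactness of $\mathcal K$ and of the set of forces, $u-u^0\to0$ in $L^1(0,T;C^1)$ as $r\to0$. The convergence is uniform in the data and in the noise. Since also $\int\|w\|_\infty\to0$,
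\[
\sM(x)=\mathsf G\,\mathsf S_0'\mathsf S_0+o(1),\qquad \mathsf G=\sM_{T-1}\mathsf S_{T-1}'\mathsf S_{T-1}\cdots\sM_1\mathsf S_1'\mathsf S_1\sM_0,
\]
uniformly. Here $\mathsf G$ is independent of $(s_0,s_0')$, and $\det\mathsf G\ge1/C_0$. All these matrices and their inverses are bounded independently of $r$. It therefore suffices to bound $\E|\mathsf G\mathsf S_0'\mathsf S_0e|^{-2}$.

For $y,y'\in\R^2$ and any invertible matrix $\mathsf G'$,
\[
\int_\R\frac{ds}{|\mathsf G'(y+sy')|^2}=\frac{\pi}{|\det\mathsf G'|\,|y\times y'|}.
\]
Write $e=(e^1,e^2)$. If $|e^2|\ge|e^1|$, integrate in $s_0$, with $\mathsf G'=\mathsf G\mathsf S_0'$, $y=e$ and $y'=(\delta e^2,0)$. Then $|y\times y'|\ge\delta/2$. Otherwise integrate in $s_0'$, with $\mathsf G'=\mathsf G$, $y=\mathsf S_0e$ and $y'=(0,\delta y^1)$. Then $|y^1|\ge|e^1|/2$, so $|y\times y'|\ge\delta/8$. In both cases the expectation is at most $C_0$, which depends on $\delta$.
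\end{proof}

Let $\Phi_{s,t}$ be the solution operator of $\cT\sigma+q\sigma=0$.

\begin{lemma}\label{free}
For every realization, $\|\Phi_{s,t}\sigma\|_*\le C\|\sigma\|_*$ for $0\le s\le t\le T$. If $r\le r_0(T)$ and $L\ge L_0(T,r)$, then for deterministic $\sigma_0$,
\begin{equation}\label{avg}
\E\|\Phi_{0,T}\sigma_0\|_*^2\le C_0e^{-aT}\|\sigma_0\|_*^2 .
\end{equation}
\end{lemma}
\begin{proof}
\textit{Step 1. The test functions.}
The equation says that $\nu\sigma/\rho$ is carried by the flow and damped at the rate $p'(\theta)$. Modify $p$ outside the range of $\theta$ so that $p'\ge a$ and all derivatives of $p$ are bounded. Let $Y(t,x,\vartheta)$ solve
\[
Y_t=-p(Y)-F(t,X_t(x)),\qquad Y(0)=\vartheta .
\]
Then $Y_\vartheta=\exp(-\int_0^tp'(Y))\le e^{-at}$. Differentiating this formula gives $|Y_{\vartheta\vartheta}|+|Y_{\vartheta\vartheta\vartheta}|\le C_0Y_\vartheta$. By Lemma \ref{high}, $|\nabla_xY|+|\nabla_xY_\vartheta|+|\nabla_xY_{\vartheta\vartheta}|\le C$. So at time $T$ the operators $\mathcal U_xg=Y_\vartheta\,g(Y)$ satisfy
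\[
|\mathcal U_xg|_j\le C_0e^{-aT/2}|g|_j\quad(j=1,2),\qquad |(\nabla_x\mathcal U_x)g|_1\le C|g|_2 .
\]
With $\phi_0(x,\cdot)=\mathcal U_x\phi(X_T(x),\cdot)$, we have
\[
\int\nu\sigma\,\phi(x,\theta)dx\Big|_{t=T}=\int\nu\sigma\,\phi_0(x,\theta)dx\Big|_{t=0}.
\]
Let $\|\cdot\|_{\mathcal H,\sM}$ be the norm of $\mathcal H$ with $\nabla_x$ replaced by $\sM^{-\top}\nabla_x$. Let $\|\cdot\|_{*,\sM}$ be the corresponding norm of $\sigma$. The bounds above give
\[
\|\phi_0\|_{\mathcal H,\sM}\le\big(C_0e^{-aT/2}+CL^{-1/2}\big)\|\phi\|_{\mathcal H}.
\]
By \eqref{k2},
\begin{equation}\label{dual}
\|\Phi_{0,T}\sigma_0\|_*\le\big(C_0e^{-aT/2}+CL^{-1/2}\big)\|\nu\sigma_0\|_{*,\sM}.
\end{equation}
The same argument applies on $[s,t]$. Since $|\sM^{\pm1}|\le C$, this proves the first assertion.

\textit{Step 2. A scalar estimate.}
For a distribution $g$ on $\TT$, let $\|g\|_{-,\sM}$ be the norm dual to
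\[
\|\phi\|_{+,\sM}=\big(\|\sM^{-\top}\nabla\phi\|_2^2+L^2\|\phi\|_2^2\big)^{1/2}.
\]
We claim that, for deterministic $g$ and large $L$,
\begin{equation}\label{scal}
\E\|g\|_{-,\sM}^2\le C_0\|g\|_{H_L^{-1}}^2 .
\end{equation}
We have $\|\sM\|_{C^\alpha}\le C$ for all realizations. So there are a deterministic smooth partition $\sum\chi_i^2=1$ and points $x_i$ such that $|\sM(x_i)^{-\top}\sM(x)^\top|\le2$ on the support of $\chi_i$. For large $L$,
\[
\sum_i\|\chi_i\phi\|_{+,\sM(x_i)}^2\le C_0\|\phi\|_{+,\sM}^2,\qquad \sum_i\|\chi_ig\|_{H_L^{-1}}^2\le C_0\|g\|_{H_L^{-1}}^2 .
\]
The second inequality is dual to the bound for $\sum\chi_i\phi_i$ given by the Cauchy-Schwarz inequality. Since $\langle g,\phi\rangle=\sum\langle\chi_ig,\chi_i\phi\rangle$,
\[
\|g\|_{-,\sM}^2\le C_0\sum_i\sum_{k\in2\pi\mathbb Z^2}\frac{|\widehat{\chi_ig}(k)|^2}{L^2+|\sM(x_i)^{-\top}k|^2}.
\]
In two dimensions $|\sM^{-\top}k|=|\sM k^\perp|/\det\sM$. By Lemma \ref{stretch}, the expectation of the reciprocal of the denominator is at most $C_0/(L^2+|k|^2)$. This proves \eqref{scal}.

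\textit{Step 3.}
Represent the functional $\phi\mapsto\int\nu\sigma_0\phi(x,\theta(0))dx$ by an inner product in $\mathcal H$. Split it as $\Sigma'+\Sigma''$, where $\Sigma''$ comes from the term $L|\phi|_2^2$. That term does not involve $\sM$, so $|\Sigma''(\phi)|\le\|\nu\sigma_0\|_*\|\phi\|_{\mathcal H,\sM}$. The part $\Sigma'$ has norm at most $\|\nu\sigma_0\|_*$ in $H_L^{-1}(\TT;H^1(\R)')$. Expand it in an orthonormal basis of $H^1(\R)$ and apply \eqref{scal} to each component. We obtain $\E\|\nu\sigma_0\|_{*,\sM}^2\le C_0\|\sigma_0\|_*^2$, and \eqref{avg} follows from \eqref{dual}.
\end{proof}

\subsection{Stabilization}

We need two more estimates. The first concerns \eqref{lin} without control.

\begin{lemma}\label{apr}
If $h=0$, then
\[
\sup_{[0,T]}\big(\cN(\sigma)+\|v\|_2\big)+\|\rot v\|_{L^2L^2}+\|\rho\dv v-q\sigma\|_{L^2L^2}\le C_L\big(\|\sigma(0)\|_*+\|v(0)\|_2\big).
\]
\end{lemma}
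\begin{proof}
Let $k=q\sigma/\rho$, $y=\nabla\Delta^{-1}k$ and $v'=v-y$. Then $\|k\|_{H^{-1}}+\|y\|_2\le C_L\|\sigma\|_*$, and
\begin{gather*}
\cT\sigma+q\sigma=-v\cdot\nabla\rho-\rho(\dv v'-\bar k),\\
\rho\dot v'-\cL v'=-\rho\dot y-\rho v\cdot\nabla u-\sigma\dot u-\nabla(\nu\bar k).
\end{gather*}
By Lemma \ref{kin}, the right side of the first equation, and also $\cT\sigma$, have $*$-norm at most $C_L(\|\sigma\|_*+\|v'\|_{H^1})$. So Lemma \ref{free} gives
\[
\|\sigma(t)\|_*\le C\|\sigma(0)\|_*+C_L\int_0^t\big(\|\sigma\|_*+\|v'\|_{H^1}\big).
\]
Next, $\dot y=\nabla\Delta^{-1}\cT k+[V_j,\nabla\Delta^{-1}\partial_j]k$ and $\cT k=(q/\rho)\cT\sigma+(q/\rho)^{\textstyle\cdot}\sigma$. The function $(q/\rho)^{\textstyle\cdot}$ is the sum of a term $\dot Fm(\theta)$ and a polynomial in $F$ with coefficients smooth in $\theta$. We use Lemma \ref{comm}, \eqref{k2}, and the inclusion $H^1\cdot W^{1,4}\subset H^1$. They give
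\[
\|\dot y\|_{4/3}\le C_L\big(1+\|\dot F\|_{H^1}\big)\|\sigma\|_*+C_L\|v'\|_{H^1},\qquad \|\sigma\dot u\|_{H^{-1}}\le C_L\|\dot u\|_{W^{1,4}}\|\sigma\|_* .
\]
Testing the second equation against $v'$ and using $\|v'\|_4^2\le C\|v'\|_2\|v'\|_{H^1}$, we get
\[
\frac d{dt}\int\rho|v'|^2+\mu\|\nabla v'\|_2^2\le C_L\|v'\|_2^2+C_L\big(1+\|\dot F\|_{H^1}^2+\|\dot u\|_{W^{1,4}}^2\big)\|\sigma\|_*^2 .
\]
Lemma \ref{high} and Gronwall's inequality finish the proof.
\end{proof}

The second estimate allows us to replace a force by a delayed one which lies in the range of the noise. Let $I_j=[j2^{-m},(j+1)2^{-m}]$, and define
\[
\Pi_mh=\sum_{1\le j<2^mT}\ \sum_{k\le m}c_{jk}\,\chi(2^mt-j)e_k,\qquad c_{jk}=2^m\int_{I_{j-1}}\langle h,e_k\rangle dt .
\]

\begin{lemma}\label{disc}
Given $L$ and $\ep>0$, there is $m$ with the following property. For every realization and every $h\in L^\infty H^{-1}$ with zero mean, the response to $h-\Pi_mh$ from zero data satisfies
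\[
\cN(\sigma(T))+\|v(T)\|_2\le\ep\|h\|_{L^\infty H^{-1}} .
\]
\end{lemma}
\begin{proof}
Otherwise there are $m_n\to\infty$, base solutions $(\rho_n,u_n)$, and forces $h_n$ of norm $1$ which violate the bound. The operators $\Pi_m$ are uniformly bounded on $L^\infty H^{-1}$. Their adjoints converge strongly to the identity on fields in $L^2H^1$ with zero mean. So $h_n-\Pi_{m_n}h_n$ is bounded in $L^\infty H^{-1}$ and tends weakly to $0$.

By Proposition \ref{wp} and Lemma \ref{high}, along a subsequence the coefficients $\rho_n,V_n,\nabla u_n,\nabla w_n,f_n$ converge uniformly. The responses $(\xi_n,z_n)$ obey \eqref{ez}. Also $\rho_nz_n$ is bounded in $L^2H^{\alpha/2}$, and its time derivative in $L^2H^{-1}$. By the Aubin-Lions lemma, a subsequence of $z_n$ converges in $L^2L^2$. The limit solves \eqref{var}, \eqref{xi} with zero data and zero force. It vanishes by the energy estimate, which is justified in Lagrangian coordinates.

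The energy inequality gives $\frac d{dt}\int\rho_n|z_n|^2\le C$. Together with $z_n\to0$ in $L^2L^2$, this implies $z_n(T)\to0$ in $L^2$. Moreover $\xi_n(T)\to0$ in $L^2$, and weakly in $H^1$. For $\|\phi\|_{\mathcal H}\le1$ we have
\[
|\phi(x,\theta(x))-\phi(x',\theta(x'))|\le C|\phi(x)-\phi(x')|_1+C|x-x'|^{\alpha/2}|\phi(x')|_1 .
\]
So the functions $\phi(x,\theta_n(x))$ lie in a fixed compact subset of $L^2$, and $\|\dv\xi_n(T)\|_*\to0$. By \eqref{Nxi} this is a contradiction.
\end{proof}

The next proposition is the main step. For $\kappa>0$ we write $\|\zeta\|=\cN(\sigma)+\kappa\|v\|_2$.

\begin{proposition}\label{stab}
There are $T$ and $r_0$ such that, for each $r\le r_0$, one can choose $L,\kappa,m$ and $C_*$ with the following property. For each point of $\mathcal S$ and each tangent vector $\zeta_0$ at it, there is a random force
\[
h=\sum_{j<2^mT}\ \sum_{k\le m}c_{jk}\,\chi(2^mt-j)e_k,\qquad |c_{jk}|\le C_*\|\zeta_0\|,
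\]
such that $c_{jk}$ depends only on $(f,w)$ on $[0,j2^{-m}]$, and the solution of \eqref{lin} with data $\zeta_0$ satisfies
\[
\E\|\zeta(T)\|\le\tfrac12\|\zeta_0\| .
\]
\end{proposition}
\begin{proof}
Let $\zeta_0=(\sigma_0,v_0)$ and $v_c=-\int\sigma_0u(0)$. Then $|v_c|\le C_0\cN(\sigma_0)$, and $\zeta_0$ is the sum of the tangent vectors $(\sigma_0,v_c)$ and $(0,v_0-v_c)$. Every object constructed below depends, at time $t$, only on $(f,w)$ on $[0,t]$.

\textit{Step 1. A model trajectory without low frequencies.}
Write $S=S_L$ and $Q=Q_L$. Let $\sigma^\flat$ solve $\cT\sigma^\flat=0$ with $\sigma^\flat(0)=S\sigma_0$. Since $V$ is Lipschitz,
\[
\|\sigma^\flat\|_{H^{-1}}+L^{-1}\|\sigma^\flat\|_2\le C\|\sigma_0\|_{H^{-1}} .
\]
We look for $\sigma^\sharp$ and a field $v^*$ with $\rot v^*=0$ such that
\begin{equation}\label{model}
\begin{cases}
\cT\sigma^\sharp+q\sigma^\sharp=-v^*\cdot\nabla\rho,\qquad \sigma^\sharp(0)=\sigma_0,\\
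\rho\dv v^*+S(v^*\cdot\nabla\rho)=Z:=Q(q\sigma^\sharp)+\dv([V,S]\sigma^\sharp)+\sigma^\flat/T,\\
\int\rho v^*=-\int\sigma^*u,\qquad\text{where }\sigma^*:=Q\sigma^\sharp+(1-t/T)\sigma^\flat .
\end{cases}
\end{equation}
Because $\cT Q=Q\cT-\dv[V,S]$, these equations imply
\begin{equation}\label{cont}
\cT\sigma^*+\dv(\rho v^*)=0,\qquad \sigma^*(0)=\sigma_0,\qquad \sigma^*(T)=Q\sigma^\sharp(T).
\end{equation}

Let $n(t)=\|\sigma^\sharp(t)\|_*+\|\sigma_0\|_{H^{-1}}$. By \eqref{h4}, \eqref{h5} and Lemma \ref{kin}, $\cN(Z)+\cN(\sigma^*)\le Cn$. Write $v^*$ as a gradient plus a constant, and test $\dv(\rho v^*)=Z+Q(v^*\cdot\nabla\rho)$ against the potential. Together with the second line of \eqref{model}, this gives
\[
\|v^*\|_2+\|\dv v^*\|_*\le C\Big(\cN(Z)+\Big|\int\rho v^*\Big|+\|v^*\cdot\nabla\rho\|_*\Big).
\]
For large $L$ the last term is absorbed by \eqref{k3}. Hence
\begin{equation}\label{vs}
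\|v^*\|_2+\|\dv v^*\|_*\le Cn,\qquad \|v^*\cdot\nabla\rho\|_*\le C\ep_Ln .
\end{equation}

This estimate also solves \eqref{model}. On irrotational $H^1$ fields, the map
\[
v\mapsto\Big(\rho\dv v+S(v\cdot\nabla\rho),\ \int\rho v\Big)
\]
is a compact perturbation of the isomorphism $v\mapsto(\dv(\rho v),\int\rho v)$, whose range is the product of the mean-free $L^2$ functions with $\R^2$. We have just seen that the map is injective, so it is invertible. Since $\int Z=0$, $v^*\in H^1$ is a bounded affine function of $\sigma^\sharp\in L^2$. The first line of \eqref{model} is then a transport equation with a bounded perturbation.

By Lemma \ref{free}, \eqref{vs} and Gronwall's inequality, $n\le C\cN(\sigma_0)$ and
\[
\|\sigma^\sharp(T)-\Phi_{0,T}\sigma_0\|_*\le C\ep_L\cN(\sigma_0).
\]
By \eqref{h4} and \eqref{k1}, $\cN(\sigma^*(T))\le C_0\|\sigma^\sharp(T)\|_*$. Therefore
\[
\E\,\cN(\sigma^*(T))\le\big(C_0e^{-aT/2}+C\ep_L\big)\cN(\sigma_0)\le\tfrac18\cN(\sigma_0).
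\]
Here we first fix $T$ large, then take $r\le r_0:=r_0(T)$, and then fix $L$ large. Finally,
\[
\rho\dv v^*-q\sigma^*=-S(v^*\cdot\nabla\rho+q\sigma^\sharp)+qS\sigma^\sharp+\dv([V,S]\sigma^\sharp)+\Big(\frac1T-\big(1-\tfrac tT\big)q\Big)\sigma^\flat .
\]
So \eqref{h4} and \eqref{h5} give
\begin{equation}\label{reg}
\|\rho\dv v^*-q\sigma^*\|_2\le C_L\cN(\sigma_0).
\end{equation}

\textit{Step 2. The model is a regular displacement of the true variation.}
Let $(\sigma,v)$ solve \eqref{lin} with $h=0$ and data $(\sigma_0,v_c)$. Put $\tilde\sigma=\sigma^*-\sigma$ and $\tilde v=v^*-v$. Define $\xi$ and $z$ by
\[
\dot\xi=\tilde v+\xi\cdot\nabla V,\qquad \xi(0)=0,\qquad z=\tilde v+\xi\cdot\nabla u .
\]
Then \eqref{xi} holds. Since $\cT\dv(\rho\xi)=\dv(\rho\tilde v)$, \eqref{cont} shows that $\tilde\sigma=-\dv(\rho\xi)$. Hence $\int\rho z=\int(\rho\tilde v+\tilde\sigma u)=0$.

Now $\nabla d=\nabla F/\nu+q\nabla\rho/\rho$. So the terms containing $\nabla\rho$ cancel in $\dv z$:
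\begin{align*}
\dv z&=\rho^{-1}(\rho\dv\tilde v-q\tilde\sigma)-q\dv\xi+\xi\cdot\nabla F/\nu+O(|\nabla u||\nabla\xi|),\\
\rot z&=-\rot v+\xi\cdot\nabla\omega+O(|\nabla u||\nabla\xi|).
\end{align*}
By \eqref{xi}, $\|\xi(t)\|_{H^1}\le C\int_0^t\|z\|_{H^1}$. Lemmas \ref{high} and \ref{apr}, \eqref{vs}, \eqref{reg} and Gronwall's inequality now give
\[
\|z\|_{L^2H^1}+\|z\|_{L^\infty L^2}\le C_L\cN(\sigma_0).
\]

We smooth $z$ in time. Let $z^\ep$ solve $\ep\dot z^\ep+z^\ep=z$ with $z^\ep(0)=0$, and let $\xi^\ep$ solve \eqref{xi} with $z^\ep$. Then $\int\rho z^\ep=0$ and $\|z^\ep\|_{L^\infty H^1}\le C_L\ep^{-1/2}\cN(\sigma_0)$. The field $\xi'=\xi-\xi^\ep-\ep z^\ep$ solves $\dot\xi'=(\xi'+\ep z^\ep)\cdot\nabla w$. Hence
\[
\|\xi-\xi^\ep\|_{L^\infty H^1}\le C_L\sqrt\ep\,\cN(\sigma_0).
\]
Define $h_1$ by inserting $(\xi^\ep,z^\ep)$ in \eqref{var}. It has zero mean, and $\|h_1\|_{L^\infty H^{-1}}\le C_{L,\ep}\cN(\sigma_0)$. At time $T$, the solution of \eqref{lin} with data $(\sigma_0,v_c)$ and force $h_1$ equals
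\[
\zeta_1=\big(\sigma^*+\dv(\rho(\xi-\xi^\ep)),\ \ v+z^\ep-\xi^\ep\cdot\nabla u\big).
\]
Using \eqref{Nxi}, we fix $\ep$ small and then $\kappa$ small so that $\E\|\zeta_1\|\le\frac14\cN(\sigma_0)$.

\textit{Step 3. The remaining initial velocity.}
Now let $(\xi,z)$ solve \eqref{var}, \eqref{xi} with $h=0$ and $z(0)=v_0-v_c$. Then $\int\rho z=0$. Put $\hat z=(1-t/\ep')_+z$, and let $\hat\xi$ solve \eqref{xi} with $\hat z$. Inserting $(\hat\xi,\hat z)$ in \eqref{var} defines the force
\[
h_2=-\frac{1_{\{t<\ep'\}}}{\ep'}\rho z+\dv\big(\mathbb B\nabla\xi''+\xi''\otimes f\big),\qquad \xi''=(1-t/\ep')_+\xi-\hat\xi .
\]
It has zero mean. By \eqref{ez}, $\|h_2\|_{L^\infty H^{-1}}\le C_{\ep'}\|v_0-v_c\|_2$. Moreover $\hat z(T)=0$ and $\|\hat\xi(T)\|_{H^1}\le C\sqrt{\ep'}\|v_0-v_c\|_2$. For small $\ep'$, the solution with data $(0,v_0-v_c)$ and force $h_2$ therefore has norm at most $\frac18\|\zeta_0\|$ at time $T$.

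\textit{Step 4.}
Take $h=\Pi_m(h_1+h_2)$. By Lemma \ref{disc}, for large $m$ this changes $\zeta(T)$ by at most $\frac18\|\zeta_0\|$. The delay in $\Pi_m$ gives the required dependence of $c_{jk}$ on the noise.
\end{proof}

\section{Proof of Theorem \ref{T}}\label{S5}

Fix $r\le r_0$ and the constants of Proposition \ref{stab}. From now on $C$ may depend on all of them and on the law of the noise. Let $\fP_n\varphi(U_0)=\E\varphi(U_n)$. By Proposition \ref{wp}, $\fP_n$ is a Feller semigroup on $\mathcal K$.

Let $\varphi$ be a smooth function of finitely many Fourier coefficients of $(\rho,u)$. For smooth data the solution is a $C^1$ function of the data and of the force, and its derivative is given by \eqref{lin}. For $n\in T\mathbb N_0$, put
\[
O(n)=\osc_{\mathcal K}\fP_n\varphi,\qquad \Gamma(n)=\sup_{U\in\mathcal S,\ \|\zeta\|\le1}|D\fP_n\varphi(U)\zeta| .
\]
These numbers are finite by Lemma \ref{apr}. The oscillation is non-increasing in time, because $\mathcal K$ is invariant.

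\subsection{Gradient estimates}

\begin{lemma}\label{grad}
We have $\Gamma(n+T)\le CO(n)+\frac12\Gamma(n)$.
\end{lemma}
\begin{proof}
Let $g=\fP_n\varphi-\min_{\mathcal K}\fP_n\varphi$. Take $h$ and $\zeta(T)$ from Proposition \ref{stab}. The response to $h$ at time $T$ is $b_m^{-1}\sum c_{jk}\,\partial U_T/\partial\eta_{mjk}$. Hence
\[
D\fP_{n+T}\varphi(U_0)\zeta_0=\E\big[Dg(U_T)\zeta(T)\big]-b_m^{-1}\sum_{j,k}\E\Big[c_{jk}\frac{\partial\,g(U_T)}{\partial\eta_{mjk}}\Big].
\]
As $U_T\in\mathcal S$, the first term is at most $\frac12\Gamma(n)\|\zeta_0\|$ in absolute value. The variable $\eta_{mjk}$ affects the force only after time $j2^{-m}$, so $c_{jk}$ does not depend on it. Integrating by parts in $\eta_{mjk}$, we bound each expectation in the finite sum by $C_*\|\mathsf p'\|_{L^1}O(n)\|\zeta_0\|$.
\end{proof}

\begin{lemma}\label{lipB}
For $U,U'\in\mathcal B$,
\[
|\fP_{n+1}\varphi(U)-\fP_{n+1}\varphi(U')|\le C\,\Gamma(n)\dist(U,U').
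\]
\end{lemma}
\begin{proof}
A point of $\mathcal X$ is determined by $(\rho,\nabla u)$. In these variables $\mathcal B$ is convex and stable under mollification. So we may assume that $U$ and $U'$ are smooth, and join them by a segment in $\mathcal B$. Its tangent vectors satisfy $\|\sigma_0\|_\infty+\|v_0\|_2\le C\dist(U,U')$.

Let $k$ solve $\dot k=0$ with $k(0)=\sigma_0/\rho(0)$. The variation of the solution is $(\rho k-\dv(\rho\xi),\,z-\xi\cdot\nabla u)$. Here $(\xi,z)$ solves \eqref{var}, \eqref{xi} with $z(0)=v_0$ and $h=-\rho k\dot u-\nabla(\nu qk)$. By Lemma \ref{Linf}, $\|h\|_{L^2(0,1;H^{-1})}\le C\|\sigma_0\|_\infty$.

Estimate \eqref{ez} remains valid on $[0,1]$. Indeed, as in \eqref{uq}, it only requires $t\|\nabla u\|_\infty^2\in L^1(0,1)$. At time $1$ the state lies in $\mathcal S$, and \eqref{Nxi} gives $\|\zeta(1)\|\le C\dist(U,U')$. Integrate along the segment.
\end{proof}

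\subsection{Exponential convergence}

\begin{lemma}\label{irr}
For each $\ep>0$ there are $l\ge1$ and an event of probability $p_\ep>0$, depending only on the noise on $[0,lT-1]$, with the following property. On this event, for all $U_0\in\mathcal K$,
\[
U_{lT-1}\in\mathcal B,\qquad \dist\big(U_{lT-1},(1,0)\big)\le\ep .
\]
\end{lemma}
\begin{proof}
First let $f=w=0$. The energy is continuous on the compact invariant set $\mathcal K$, and it attains its minimum only at $(1,0)$. It decreases strictly over a unit of time from any other state. Indeed, otherwise $\nabla u=0$, so $u=0$ and $\nabla P=0$. By compactness, $U_n\to(1,0)$ uniformly on $\mathcal K$.

Choose $l$ so large that the distance at time $lT-1$ is at most $\ep/2$, and that $\mathcal K$ has been absorbed in $\mathcal B$ under every admissible pair. By Proposition \ref{wp}, the conclusion holds whenever $\sup|f|$ and the $|\mathbf a_n|,|\mathbf a_n'|$ are small enough on $[0,lT-1]$. By (N1)--(N3), this has positive probability.
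\end{proof}

\noindent\textit{Proof of Theorem \ref{T}.}
Part 1) was proved in Section \ref{S3}. Run two solutions from $\mathcal K$ with the same noise. Lemmas \ref{grad}--\ref{irr} give, with a constant $C_3$ independent of $\ep$,
\[
O(n+lT)\le(1-p_\ep)O(n)+C_3p_\ep\ep\,\Gamma(n),\qquad \Gamma(n+lT)\le C_3O(n)+\tfrac12\Gamma(n).
\]
Take $\ep=1/(8C_3^2)$ and $Y=O+4C_3p_\ep\ep\,\Gamma$. Then
\[
Y(n+lT)\le\max\{1-p_\ep/2,\ 3/4\}\,Y(n).
\]
Hence, for all integers $n\ge0$,
\begin{equation}\label{osc}
\osc_{\mathcal K}\fP_n\varphi\le Ce^{-c'n}\big(O(0)+\Gamma(0)\big)
\end{equation}
with some $c'>0$.

Now let $\varphi$ be $1$-Lipschitz for $\dist$. Extend it to $C^0\times L^2$, compose it with the Fej\'er means of order $N$, and mollify in the resulting finite-dimensional space. This gives $\varphi_N$ with $|\varphi-\varphi_N|\le CN^{-\alpha}$ on $\mathcal K$, and with $O(0)+\Gamma(0)\le CN^2$ for $\varphi_N$. Taking $N$ of order $e^{c'n/3}$ in \eqref{osc}, we get
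\[
\osc_{\mathcal K}\fP_n\varphi\le Ce^{-cn},\qquad c=\alpha c'/3 .
\]

The Krylov-Bogolyubov argument gives a stationary measure $\mathfrak m$ on $\mathcal K$, and \eqref{mix} follows for $U_0\in\mathcal K$. Every bounded set is absorbed in $\mathcal B\subset\mathcal K$ in a deterministic time. So \eqref{mix} holds on all of $\mathcal X$. Integrating the limit in \eqref{mix}, for bounded $\varphi$, against any stationary measure shows that this measure equals $\mathfrak m$. This proves 2).

Finally, let $\int\varphi\,d\mathfrak m=0$. The orbit of $U_0$ stays in a deterministic bounded set. By \eqref{mix} and the Markov property, $|\E\varphi(U_j)\varphi(U_k)|\le Ce^{-c|k-j|}$. Hence $\E|\sum_{k<n}\varphi(U_k)|^2\le Cn$. The Borel-Cantelli lemma gives 3) along the squares. The full limit follows because $\varphi(U_k)$ is bounded. \hfill$\Box$

\end{document}
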